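# Irreducible four-manifolds with nonzero Bauer–Furuta invariant and zero Seiberg–Witten invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed irreducible smooth 4-manifolds with $b_1=0$ and $b^+>1$ whose Bauer–Furuta invariant is nonzero, although the Seiberg–Witten invariants of the manifold and of all its finite covers vanish. The fundamental group can be taken to be virtually $\mathbb Z^2$. The examples come in infinite homeomorphic families. We compute their Yamabe invariants and show that some satisfy the strict Hitchin–Thorpe inequality but admit no Einstein metric.

## 1. Introduction

Four-manifolds are smooth, closed, connected and oriented. A 4-manifold is *irreducible* if in every smooth decomposition $M'\#M''$ one summand is a homotopy sphere.

The Bauer–Furuta invariant [BF] refines the Seiberg–Witten invariant, and it is strictly stronger on connected sums. This raises the following problem.

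> **Problem.** Find an irreducible 4-manifold with nontrivial Bauer–Furuta invariant and trivial Seiberg–Witten invariant.

We require $b^+\ge2$, since for $b^+=0$ the Bauer–Furuta invariant is nontrivial for formal reasons. I recall the problem in this form from the list [K3]. Khandhawit, Lin and Sasahira [KLS, §1] describe computations on irreducible manifolds, beyond the reach of the Seiberg–Witten invariant, as the long-term goal of their gluing theory.

**Previous results.** Bauer [B] proved nonvanishing for suitable connected sums of up to four symplectic manifolds. Ishida and Sasahira [IS] treated summands with $b_1>0$. Furuta, Kametani and Minami [FKM] proved nonvanishing for spin manifolds with the rational cohomology ring of $K3\#K3$. Ishida and LeBrun [IL1, IL2] turned Bauer's theorem into monopole classes, and used these to obstruct Einstein metrics, compute Yamabe invariants and distinguish smooth structures on connected sums.

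Irreducible manifolds without almost complex structures are also known; see Kotschick [Ko1] and Baykur–Stipsicz–Szabó [BSS]. The gauge theory used for such manifolds is the Seiberg–Witten invariant of a finite cover. To my knowledge, no manifold as in the Problem was known.

**New results.** Let $\eta$ be the stable Hopf class and $\mathcal Y$ the Yamabe invariant. "The Seiberg–Witten invariants vanish" means that they vanish for all spin$^c$ structures, including the invariants with insertions from $H_1$.

**Theorem A.** *Let $k\in\{2,3\}$. Let $X_1,\dots,X_k$ be minimal symplectic 4-manifolds with $\pi_1(X_i)=\mathbb Z/k$ and $b^+(X_i)\equiv3 \pmod 4$. Put $c=\sum c_1^2(X_i)$. There is a 4-manifold $M$, with $b_1=0$ and the intersection form of $X_1\#\cdots\#X_k$, such that:*

1. *$M$ is irreducible.*
2. *For some spin$^c$ structure, the Bauer–Furuta invariant of $M$ has underlying nonequivariant class $\eta^k\ne0$.*
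3. *The Seiberg–Witten invariants of $M$ and of all its finite covers vanish. If every $b^-(X_i)\geq3$, this also holds for the opposite orientation.*
4. *$\mathcal Y(M)\le-4\pi\sqrt{2c}$, with equality if the $X_i$ are Kähler surfaces. If $c<12(k-1)$, then $M$ has no Einstein metric.*

*For $k=2$, the group $\pi_1(M)$ contains $\mathbb Z^2$ with index four.*

**Theorem B.** *Each row below is realized by infinitely many homeomorphic, pairwise nondiffeomorphic manifolds with $b_1=0$ that satisfy (1) and (2), and satisfy (3) in both orientations.*

| | $(b^+,b^-)$ | $\mathcal Y$ | Further properties |
|---|---|---|---|
| (a) | $(6,38)$ | $0$ | $\pi_1$ is virtually $\mathbb Z^2$ |
| (b) | $(9,57)$ | $0$ | $b^+$ is odd, so (3) is not forced by parity |
| (c) | $(4n+6,\,20n+30)$, any $n\ge1$ | $-16\pi$ | $\pi_1$ is virtually $\mathbb Z^2$; $2\chi>3\lvert\sigma\rvert$; no Einstein metric |

This solves the Problem as stated. Our fundamental groups are infinite, and **the simply connected version is not settled here**.

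**Method.** The key idea comes from [IL1]: the classes $\sum\pm c_1(X_i)$, with independent signs, survive connected sum as monopole classes. They then control both curvature and diffeomorphism type. We show that they also survive a surgery on a loop which makes the fundamental group freely indecomposable.

The main point is to exclude simply connected summands. As in [Ko1], we pass to a cover, where such a summand would be repeated. The Seiberg–Witten invariants of the cover vanish, so we count stable stems instead: a class $\eta^k$ leaves room for at most $k$ summands with $b^+>0$.

## 2. Tools

### Surgery on a loop

Let $\gamma\subset Z$ be an embedded framed loop with exterior $Z^\circ$. Let $Z'=Z^\circ\cup(D^2\times S^2)$ be the result of surgery. Call $\gamma$ *primitive* if $u(\gamma)=1$ for some $u\in H^1(Z;\mathbb Z)$.

**Lemma 1.** *If $[\gamma]\neq0$ in $H_1(Z;\mathbb R)$, every spin$^c$ structure on $Z'$ agrees on $Z^\circ$ with a unique one on $Z$. If $\gamma$ is primitive, this correspondence is a bijection. It is then compatible with an isometry $H^2(Z';\mathbb Z)\cong H^2(Z;\mathbb Z)$ and with $c_1$.*

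*Proof.* Excision and duality give $H^2(Z,Z^\circ)=0$ and $H^3(Z,Z^\circ)=\mathbb Z$. The generator of the latter maps to the Poincaré dual of $[\gamma]$, which has infinite order. Hence $H^2(Z)\to H^2(Z^\circ)$ is an isomorphism.

Similarly $H^2(Z',Z^\circ)=\mathbb Z$ and $H^3(Z',Z^\circ)=0$. The map $H^1(Z)=H^1(Z^\circ)\to H^2(Z',Z^\circ)$ is evaluation on $\gamma$. If $\gamma$ is primitive this map is onto, so $H^2(Z')\to H^2(Z^\circ)$ is also an isomorphism.

Every class in $H_2(Z)$ is represented by a surface in $Z^\circ$, so the intersection forms agree. The statements about spin$^c$ structures follow because these form torsors over $H^2$. ∎

### The Bauer–Furuta invariant

The invariant $BF(X,\mathfrak s)$ is an $S^1$-equivariant stable class of maps parametrized by the Picard torus of $X$. Restrict it to one point of the torus and forget the action. This gives a stable homotopy class, defined up to sign,

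$$
\beta(X,\mathfrak s)\in\pi^{\rm st}_{n(X,\mathfrak s)},\qquad
n(X,\mathfrak s)=\frac{c_1(\mathfrak s)^2-\sigma(X)}4-b^+(X).
$$

We call $n$ the *stem*. It is additive under connected sum. We use the following known results.

**(B1)** [B, Theorem 1.1] The invariant $BF$ of a connected sum is the smash product of the invariants of the summands. In particular, $\beta$ is multiplicative.

**(B2)** [KLS, Corollary 1.7] Suppose $[\gamma]\ne0$ in $H_1(Z;\mathbb R)$, and $\mathfrak s,\mathfrak s'$ agree on $Z^\circ$. Then $BF(Z',\mathfrak s')$ is the restriction of $BF(Z,\mathfrak s)$ to the subtorus given by the classes in $H^1(Z;\mathbb R)$ vanishing on $\gamma$. In particular, $\beta(Z',\mathfrak s')=\pm\beta(Z,\mathfrak s)$.

For nonprimitive $\gamma$ there may be several such $\mathfrak s'$, and the gluing proof in [KLS] applies to each. We need that case only for the covers in §5.

**(B3)** [KLS, Corollary 1.9; for closed manifolds due to Frøyshov] If $X$ contains an embedded sphere of square zero which is nonzero in $H_2(X;\mathbb R)$, then $BF(X,\mathfrak s)=0$ for all $\mathfrak s$.

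**(B4)** [B, Proposition 4.4] Suppose $b_1(X)=0$, $b^+(X)\equiv3\pmod4$ and $n(X,\mathfrak s)=1$. Then $\beta(X,\mathfrak s)=SW(X,\mathfrak s)\,\eta$.

**(B5)** [IL1, IL2] If $b^+(X)\ge2$ and $BF(X,\mathfrak s)\neq0$, then $c_1(\mathfrak s)$ is a *monopole class*: the Seiberg–Witten equations have a solution for every metric. There are finitely many monopole classes.

**(T)** [T1, T2; see also Ko2] Let $X$ be symplectic with $b^+>1$ and canonical spin$^c$ structure $\mathfrak s_X$. Then $\mathfrak s_X$ and its conjugate have expected dimension zero and $SW=\pm1$. If $X$ is minimal and $SW(X,\mathfrak s_X\otimes E)\neq0$, then $E^2\ge0$. (The class $E$ is represented by an embedded symplectic curve whose components of negative square are exceptional spheres.) In particular, $c_1^2(X)\geq 0$ for minimal $X$.

Recall that $\eta^2$ and $\eta^3$ are nonzero. We also need a standard degree calculation.

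**Lemma 2.** *If $b^+(X)>0$ and $\beta(X,\mathfrak s)\ne0$, then $n(X,\mathfrak s)\ge1$. If $b^+(X)=0$ and $n(X,\mathfrak s)=0$, then $\beta(X,\mathfrak s)=\pm1$.*

*Proof.* Negative stems vanish, so assume $n=0$. Put $b=b^+(X)$. The class is represented by an equivariant map $f:S^V\to S^W$, where

$$V=\mathbb R^m\oplus\mathbb C^{a+d},\qquad W=\mathbb R^{m+b}\oplus\mathbb C^a,\qquad 2d=b.$$

On fixed sets, $f$ is the standard inclusion $S^m\to S^{m+b}$.

The equivariant Thom classes satisfy $f^*U_W=\deg(f)\,U_V$. Restrict this identity to $S^m$, and write $H^*(BS^1)=\mathbb Z[x]$. The right side becomes $\deg(f)\,x^{a+d}$ times the generator of $\tilde H^m(S^m)$. The left side becomes zero if $b>0$, and $\pm x^a$ times that generator if $b=0$. ∎

In particular, $\beta=\pm1$ for every spin$^c$ structure on a manifold with $b_2=0$.

## 3. The construction

Let $Q=S^1\times\mathbb{RP}^3$ and

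$$Z=X_1\#\cdots\#X_k\#Q .$$

Choose generators $a_i$ of $\pi_1(X_i)$. Write $\pi_1(Q)=\langle t\rangle\times\langle h\rangle$, where $t$ is the circle factor and $h^2=1$. Put

$$G=\langle a_1\rangle*\cdots*\langle a_k\rangle,\qquad w=a_1\cdots a_k\in G.$$

Let $\gamma\subset Z$ be an embedded loop representing $wt^{-1}$. **Define $M$ by surgery on $\gamma$**, with either framing.

The element $w$ has infinite order, so $\Gamma=\pi_1(M)$ is the amalgamated product

$$
\Gamma=G*_{w=t}(\mathbb Z\times\mathbb Z/2)
=\langle a_1,\dots,a_k,h\mid a_i^k,\ h^2,\ [w,h]\rangle .
$$

It is generated by torsion elements, so $b_1(M)=0$.

For $k=2$, each $a_i$ inverts $w$. Thus $\langle w\rangle$ is normal, with quotient $\langle a_1\rangle*\langle h\rangle$. The elements $w$ and $(a_1h)^2$ therefore generate a subgroup $\mathbb Z^2$ of index four.

The loop $\gamma$ is primitive. Lemma 1 gives

$$H^2(M;\mathbb Z)=\bigoplus_i H^2(X_i;\mathbb Z)\oplus H^2(Q;\mathbb Z),$$

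where the sum is orthogonal and the last group is $\mathbb Z/2$. Spin$^c$ structures $\mathfrak s$ on $M$ correspond to tuples $(\mathfrak s_1,\dots,\mathfrak s_k,\mathfrak s_Q)$. By (B1), (B2) and Lemma 2,

$$
\beta(M,\mathfrak s)=\pm\prod_{i=1}^k\beta(X_i,\mathfrak s_i). \tag{3.1}
$$

Take each $\mathfrak s_i$ to be the canonical structure or its conjugate. Then (T) and (B4) give $\beta(M,\mathfrak s)=\eta^k\neq0$. This proves Theorem A(2). By (B5), all the classes

$$
\pm c_1(X_1)\pm\cdots\pm c_1(X_k) \tag{3.2}
$$

are monopole classes of $M$.

## 4. Irreducibility

Suppose $M=M'\#M''$.

### Step 1. One summand is simply connected

It suffices to show that $\Gamma$ is not a nontrivial free product. Otherwise $\Gamma$ acts on its Bass–Serre tree without inversions, with trivial edge stabilizers and with no global fixed vertex.

The element $h$ has order two, so it fixes exactly one vertex $v$. Since $w$ commutes with $h$, it also fixes $v$. By the Kurosh theorem, the stabilizer $G_v$ of $v$ in $G$ is a free factor, say $G=G_v*B$. As $w\in G_v$,

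$$
G/\langle\!\langle w^2\rangle\!\rangle=\big(G_v/\langle\!\langle w^2\rangle\!\rangle\big)*B.
$$

The left side is $(\mathbb Z/2)^2$ if $k=2$. If $k=3$, it is the cocompact Fuchsian group of the orbifold $S^2(3,3,3,2)$. It is thus finite or one-ended, hence freely indecomposable. In both cases the image of $w$ is nontrivial.

It follows that $B=1$. Then $G$ and $h$ both fix $v$. They generate $\Gamma$, which is a contradiction.

We may therefore assume $\pi_1(M'')=1$.

### Step 2. $b^+(M'')=0$

Define $\Gamma\to\mathbb Z/k$ by $a_i\mapsto1$ and $h\mapsto0$. Then $t=w\mapsto0$. Let $\tilde M$ and $\tilde Z$ be the corresponding connected $k$-fold covers of $M$ and $Z$.

The cover restricts to the universal cover $\tilde X_i$ over each $X_i$, and is trivial over $Q$. Hence, for some $r$,

$$
\tilde Z=\tilde X_1\#\cdots\#\tilde X_k\ \#\ kQ\ \#\ r(S^1\times S^3).
$$

Each $\tilde X_i$ is symplectic and simply connected. Multiplicativity of $\chi+\sigma$ gives

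$$
b^+(\tilde X_i)=k\,b^+(X_i)+k-1\equiv3\pmod4. \tag{4.1}
$$

So $\tilde Z$ has a spin$^c$ structure with $\beta=\eta^k$, by (B1), (B4), (T) and Lemma 2.

The manifold $\tilde M$ is obtained from $\tilde Z$ by surgery on the $k$ lifts $\gamma_1,\dots,\gamma_k$ of $\gamma$. Let $u_j\in H^1(\tilde Z;\mathbb Z)$ be the class dual to $t^{-1}$ on the $j$-th copy of $Q$, extended by zero. After renumbering, $u_j(\gamma_l)=\delta_{jl}$. So each successive surgery is on a primitive loop. By Lemma 1 and (B2), $b^+(\tilde M)=\sum b^+(\tilde X_i)$, and there is a spin$^c$ structure with

$$
\beta(\tilde M,\tilde{\mathfrak s})=\eta^k\ne0,\qquad n(\tilde M,\tilde{\mathfrak s})=k. \tag{4.2}
$$

On the other hand, $M''$ is simply connected, so

$$\tilde M=\tilde M'\ \#\ kM''$$

for a connected cover $\tilde M'$ of $M'$. By (4.1),

$$
b^+(\tilde M')=b^+(\tilde M)-k\,b^+(M'')\ \ge\ b^+(\tilde M)-k\,b^+(M)=k(k-1)>0 .
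$$

Suppose $b^+(M'')>0$. Then $\tilde M$ is a sum of $k+1$ manifolds, each with $b^+>0$. By (4.2) and (B1), the restriction of $\tilde{\mathfrak s}$ to each has $\beta\neq0$. By Lemma 2, each has stem at least one. The total stem is then at least $k+1$, contradicting (4.2).

### Step 3. $b_2(M'')=0$

This step adapts the usual argument for minimal symplectic manifolds [Ko2].

Let $\mathfrak s$ be a spin$^c$ structure on $M$ that is canonical on every $X_i$. Write $\mathfrak s=\mathfrak s'\#\mathfrak s''$. Since $\beta(M,\mathfrak s)\ne0$, we have $\beta(M'',\mathfrak s'')\neq0$. Its stem is therefore nonnegative, which by Step 2 means

$$c_1(\mathfrak s'')^2\ge-b_2(M'').$$

By Donaldson's theorem [D], the intersection form of $M''$ is diagonal. The coordinates of $c_1(\mathfrak s'')$ in a diagonal basis are odd, so they all equal $\pm1$.

Suppose $b_2(M'')>0$. Changing the sign of one coordinate replaces $\mathfrak s''$ by $\mathfrak s''\otimes E$, where $E^2=-1$. Both structures have stem zero, so both have $\beta=\pm1$ by Lemma 2. Hence

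$$\beta(M,\mathfrak s\otimes E)=\eta^k.$$

Write $E=(E_1,\dots,E_k,E_Q)$. By (3.1), every $\beta(X_i,\mathfrak s_{X_i}\otimes E_i)$ is nonzero. These $k$ classes have stems at least one, with sum $k$, so each stem equals one. By (B4), every $SW(X_i,\mathfrak s_{X_i}\otimes E_i)$ is odd. Since $X_i$ is minimal, (T) gives $E_i^2\ge0$. This contradicts $\sum E_i^2=E^2=-1$.

Thus $M''$ is simply connected with $b_2=0$, so it is a homotopy sphere. This proves Theorem A(1). ∎

## 5. Vanishing of the Seiberg–Witten invariants

Let $\hat M\to M$ be a connected cover of degree $D\ge1$. It is obtained from a degree $D$ cover $\hat Z\to Z$ by surgery on the $D$ lifts of $\gamma$. The manifold $\hat Z$ is a connected sum of covers of the $X_i$, covers of $Q$, and copies of $S^1\times S^3$. In particular,

$$\hat Z=Z_1\#Z_2\quad\text{with}\quad b^+(Z_1),\,b^+(Z_2)>0.$$

A connected degree $e$ cover of $X_i$ has $b^+\geq4e-1\ge3e$. Hence $b^+(\hat M)\ge b^+(\hat Z)\ge3kD$. Since $\Gamma$ has $k+1$ generators, Schreier's formula gives $b_1(\hat M)\le kD+1$. Therefore $b^+(\hat M)>b_1(\hat M)+1$.

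In this range, $BF$ determines the Seiberg–Witten invariants as follows [BF, §3]. Take a finite-dimensional representative $f$ which is a linear inclusion on fixed sets. Choose a small fixed vector $v$ outside the image of that inclusion, and make $S=f^{-1}(v)$ transverse. The invariants are integrals over $S/S^1$ of products of classes from the Picard torus and powers of the Chern class of $S\to S/S^1$.

**Case 1: the lifts of $\gamma$ are linearly dependent in $H_1(\hat Z;\mathbb R)$.** A nontrivial integral combination of their push-offs bounds a 2-chain in their exterior. Cap it with surgery discs. The resulting cycle has nonzero intersection with one of the spheres $\{0\}\times S^2$. That sphere is essential and has square zero, so the invariants vanish by (B3).

**Case 2: the lifts are linearly independent.** This includes $D=1$. By Lemma 1, (B2) and (B1), every $BF(\hat M,\mathfrak s)$ is represented by a fibrewise product $f_1\times f_2$ over the Picard torus. On fixed sets, $f_j$ is an inclusion of codimension $b^+(Z_j)>0$.

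Choose $v=(v_1,v_2)$ with each $v_j$ outside the corresponding image. The torus $T^2$, acting factorwise, then acts freely on $S$. So transversality can be achieved $T^2$-equivariantly.

Classes from the Picard torus descend to $S/T^2$. So does the Chern class of $S\to S/S^1$, because the standard character of the diagonal circle extends to $T^2$. Since $\dim S/T^2<\dim S/S^1$, all the integrals vanish.

The argument used only that $\pi_1(X_i)=\mathbb Z/k$ and $b^+(X_i)\ge3$. It therefore applies to the opposite orientation when every $b^-(X_i)\ge3$. This proves Theorem A(3). ∎

## 6. Curvature

A manifold with $b^+\geq2$ and a monopole class $a$ has no metric of positive scalar curvature. Moreover, every metric satisfies LeBrun's estimates [L1, L2, IL2]:

$$
\int s^2\,d\mu\ge32\pi^2(a^+)^2,\qquad
\frac1{4\pi^2}\int\Big(\frac{s^2}{24}+2|W_+|^2\Big)d\mu\ge\frac23(a^+)^2 .
$$

For the classes (3.2), $(a^+)^2\ge a^2=c$.

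When $\mathcal Y\le0$, one has $\mathcal Y^2=\inf_g\int s^2d\mu$ [L1]. The first estimate thus gives $\mathcal Y(M)\le-4\pi\sqrt{2c}$. The same argument applies to $Z$.

Suppose the $X_i$ are Kähler. Then $\mathcal Y(X_i)=-4\pi\sqrt{2c_1^2(X_i)}$ by [L1]. Since $\mathcal Y(Q)>0$, Kobayashi's connected sum inequality [Kb] gives

$$\mathcal Y(Z)\ge-\Big(\sum\mathcal Y(X_i)^2\Big)^{1/2}=-4\pi\sqrt{2c}.$$

Surgery in codimension at least three does not decrease a nonpositive Yamabe invariant [PY]. Hence $\mathcal Y(M)=-4\pi\sqrt{2c}$.

For an Einstein metric, the left side of the second estimate equals

$$(2\chi+3\sigma)(M)=c-4(k-1).$$

Thus $c-4(k-1)\ge\frac23c$, that is, $c\ge12(k-1)$. This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

### Building blocks

Let $E(2n)_{k,kq}$ be an elliptic surface over $\mathbb{CP}^1$ with Euler characteristic $24n$ and two multiple fibres, of orders $k$ and $kq$. It is a minimal Kähler surface with

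$$\pi_1=\mathbb Z/k,\qquad (b^+,b^-)=(4n-1,\,20n-1),\qquad c_1^2=0;$$

see [BHPV, GS]. Let $f$ be the class of the reduced fibre of multiplicity $kq$. The canonical bundle formula gives, modulo torsion,

$$
K=(2nkq-q-1)f,\qquad f\ne0. \tag{7.1}
$$

Next, take an Enriques surface without $(-2)$-curves and an ample line bundle $L$ on it with $L^2=4$. By Reider's theorem [BHPV], $|2L|$ has no base points. Let $R$ be the double cover associated with $L$ and a smooth member of $|2L|$.

The branch curve is ample, so $\pi_1(R)$ is the fundamental group $\mathbb Z/2$ of the Enriques surface [C]. The canonical bundle of $R$ is ample, with $K_R^2=2L^2=8$ and $\chi(\mathcal O_R)=2+L^2/2=4$. Thus $R$ is minimal and $(b^+,b^-)(R)=(7,31)$.

For $q\ge1$, apply Theorem A to the following data:

- **(a)** $k=2$, $X_1=E(2)_{2,2q}$, $X_2=E(2)_{2,2}$.
- **(b)** $k=3$, $X_1=E(2)_{3,3q}$, $X_2=X_3=E(2)_{3,3}$.
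- **(c)** $k=2$, $X_1=E(2n)_{2,2q}$, $X_2=R$.

Call the resulting manifolds $M_q$. They have the stated Betti numbers and Yamabe invariants. In case (c), $\sigma<0$ and $2\chi+3\sigma=4$, so the strict Hitchin–Thorpe inequality holds. Since $c=8<12$, there is no Einstein metric.

### Homeomorphism type

There are finitely many homeomorphism types of 4-manifolds with a given finite fundamental group and Euler characteristic [HK]. So we may restrict to infinitely many $q$ for which the surfaces $X_1$ are all homeomorphic. Fix one such value $q_0$.

These homeomorphisms preserve orientation because $\sigma\neq0$. They induce homeomorphisms $Z_{q_0}\to Z_q$ respecting the free factors of the fundamental group. By Quinn's straightening theorem for 0- and 1-handles [FQ, §8.1], each can be isotoped to be a diffeomorphism near $\gamma$.

The construction in §3 allows any generators $a_i$ and either framing. We may therefore use the image of the framed loop $\gamma$ to define $M_q$. With these choices, all the $M_q$ are homeomorphic.

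### Diffeomorphism type

We use the bandwidth argument of [IL1]. The set

$$\{c_1(\mathfrak s):\beta(M_q,\mathfrak s)\neq0\}\subset H^2(M_q;\mathbb Z)/\text{torsion}$$

is finite by (B5). So the largest divisibility of a difference of two distinct elements is a finite number. It is a diffeomorphism invariant within each family, since the nonzero signature forces diffeomorphisms to preserve orientation.

Changing the first sign in (3.2) gives two elements with difference $2c_1(X_1)$. By (7.1), this invariant is at least $2(2nkq-q-1)$, where $n=1$ in cases (a) and (b). It tends to infinity with $q$. Hence the $M_q$ represent infinitely many diffeomorphism types. ∎
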